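\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Span}{span}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bn}{\mathbf n}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1}\\}
\newcommand{\epf}{\hfill\rule{2mm}{2mm}\medbreak}
\theoremstyle{definition}
\newtheorem{cond}{\textsc{Condition}}[section]
\theoremstyle{remark}
\newtheorem{rem}{\textsf{Remark}}
\theoremstyle{plain}
\newtheorem{theo}{\textsc{Theorem}}
\newtheorem{lem}{\textsf{Lemma}}[section]
\newtheorem{prop}{\textsc{Proposition}}[section]

\title{Smooth isometric embeddings of closed manifolds in dimension
$\frac{n(n+1)}2+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
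\maketitle

\begin{abstract}
This paper deals with global smooth isometric embeddings of a closed Riemannian
manifold of dimension $n\geqslant3$ into the Euclidean space of dimension
$n(n+1)/2+1$, the dimension conjectured by Gromov. We show that such an embedding
exists as soon as the Gauss equation has a continuous nondegenerate solution. We
then verify this condition for every closed Riemannian manifold of dimension $n=3$
or $n\geqslant13$, and for every parallelizable one. The proof treats a rank one
term added to the metric as an additional unknown, which is removed by
corrugations.
\end{abstract}

\section{Introduction}
\subsection{Presentation of the problem and main results}

Let $(M,g)$ be a closed Riemannian manifold of class $\mc C^\infty$ and of
dimension $n\geqslant3$. We set
\[
s_n:=\frac{n(n+1)}2,\qquad q:=s_n+1,\qquad m:=s_{n-1},\qquad p:=q-n=m+1.
\]
We look for a smooth embedding $u:M\to\R^q$ such that
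\begin{equation}\label{iso}
g_u:=du\cdot du=g\quad\mbox{on }M.
\end{equation}
System \eqref{iso} has exactly one more unknown than equations. A smooth map $u$
is \emph{strictly short} if $g-g_u$ is positive definite. Gromov conjectured that
every strictly short map into $\R^q$ is a uniform limit of smooth solutions of
\eqref{iso} (see \cite[Conjecture 3.A]{Gro22} and the survey \cite{Gro17}).

Let $N$ be a Euclidean vector bundle of rank $p$ such that $TM\oplus N$ is trivial.
Since $p>n$, it is isomorphic to the normal bundle of any immersion $M\to\R^q$. We
call \emph{form} a linear map $B:S^2T_xM\to N_x$. The second fundamental form $B_u$
of a solution of \eqref{iso} satisfies the Gauss equation
\begin{equation}\label{gauss}
\gamma(B)=R_g,\qquad\mbox{where }
\gamma(B)_{ijkl}:=B_{ik}\cdot B_{jl}-B_{il}\cdot B_{jk}
\end{equation}
and $R_g$ is the curvature tensor. We say that
\begin{itemize}
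\item a covector $\eta\neq0$ is \emph{noncharacteristic} for $B$ if $B$ is
injective on $S^2\ker\eta$;
\item $B$ is \emph{ordinary} if it has a noncharacteristic covector, and an
immersion $u$ is \emph{ordinary} if $B_u$ is ordinary at every point.
\end{itemize}
The following condition involves no differential equation.

\begin{cond}\label{cond}
There exists a continuous field $\widehat B$ of ordinary forms on $M$ which solves
\eqref{gauss}.
\end{cond}

It is clearly necessary for \eqref{iso} to have an ordinary solution. Our first
result states that it is sufficient.

\begin{theo}\label{th1}
Let $n\geqslant3$ and assume Condition \ref{cond}. Then every strictly short map
$M\to\R^{s_n+1}$ is a uniform limit of ordinary $\mc C^\infty$ isometric embeddings
of $(M,g)$.
\end{theo}

In large dimension the condition always holds.

\begin{theo}\label{th2}
Every closed Riemannian manifold of dimension $n\geqslant13$ satisfies Condition
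\ref{cond}. Hence it has a $\mc C^\infty$ isometric embedding into any ball of
$\R^{n(n+1)/2+1}$.
\end{theo}

In smaller dimension we obtain the following.

\begin{theo}\label{th3}
Condition \ref{cond} holds for every metric on $M$ in each of the following cases:
\begin{enumerate}
\item $n=3$. Thus every closed Riemannian $3$-manifold has a $\mc C^\infty$
isometric embedding into $\R^7$.
\item $n\geqslant3$, and $M$ is stably parallelizable and has a nowhere vanishing
vector field (for instance a torus, a compact Lie group or an odd-dimensional
sphere).
\end{enumerate}
\end{theo}

\begin{rem}
For $4\leqslant n\leqslant12$ and an arbitrary topology, we do not know whether
Condition \ref{cond} always holds. In these dimensions the conjecture is only
reduced to that question. Moreover, \cite[Conjecture 3.A]{Gro22} also allows
boundaries and curved targets, and predicts a bound on the curvature of the
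approximating maps. We do not address these points.
\end{rem}

\subsection{State of the art}

Nash \cite{Nash56} proved that $(M,g)$ has a smooth isometric embedding in
dimension $3s_n+4n$. This was lowered to $s_n+2n+3$ by Gromov \cite{Gro86} and to
$\max\{s_n+2n,s_n+n+5\}$ by G\"unther \cite{Gun}, which gives $14$ for $n=3$. These
proofs use free maps, which do not exist below dimension $s_n+n$. The linearization
of \eqref{iso} at some non-free maps was inverted by De Leo \cite{DeL}, down to
about $s_n+n-\sqrt{n/2}$. In the other direction, a generic metric has no smooth
isometric immersion in dimension $s_n-1$, even locally \cite{GR}.

Concerning the local problem, dimension $s_n$ suffices for analytic metrics by the
Janet--Cartan theorem. For smooth metrics this fails when $n=2$ \cite{OAI2} and
holds when $n=4$ \cite{Long}; see also \cite{YW} for $n\geqslant5$. In regularity
$\mc C^{1,\alpha}$, $\alpha<1$, flexibility in our codimension $p$ is obtained in
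\cite{CHIL} for the Monge--Amp\`ere system, with an extension to isometric
immersions of balls.

The closest work is \cite{OAI}, where every closed surface is isometrically
immersed in $\R^4$; this is the case $n=2$ of the existence problem. Its analytic
scheme consists of corrugations in a noncharacteristic direction, solved to a high
finite order and followed by a smoothing iteration. We use the same scheme, and
Propositions \ref{exact} and \ref{large} are higher-dimensional counterparts of
results of \cite{OAI}. The geometric part of \cite{OAI}, which keeps the later
directions noncharacteristic, relies on a global normal field and on boundary
curves with finitely many crossings. We replace it by a different argument.

That argument has an analogue in control theory. In \cite{DL}, Duprez and Lissy first
control a parabolic system with one additional force, and then eliminate this force
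by solving an underdetermined system algebraically (see also \cite{CL} and
\cite[Section 2.3.8]{Gro86}). The elimination works under a condition of linear
independence of some coefficients, seen as functions of one distinguished variable.
Here the additional force is a rank one tensor and the distinguished variable is
the fast variable of a corrugation. We borrow the rank one decompositions and
the loops of Nash and Kuiper \cite{Nash54,Kui}, the absorption of errors in their
coefficients from \cite{Kal}, and the wiggling of a hypersurface from the holonomic
approximation theorem \cite{EM}.

Compared with these works, the present paper brings the following:
\begin{itemize}
\item For $n=3$ and $n\geqslant13$, the excess of the target dimension over the
lower bound $s_n$ drops from at least $2n$ to $1$, with no assumption on the metric
or on the topology.
\item For every $n\geqslant3$, the existence of an ordinary solution of \eqref{iso}
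becomes a question about sections of a finite-dimensional algebraic family.
\end{itemize}

\section{Deformations of the second fundamental form}\label{sec:alg}

When the point $x$ is fixed, we write $T$ and $N$ for $T_xM$ and $N_x$. Let
$B^*:N\to S^2T^*$ be the transpose of $B$, and let $\eta T^*$ be the space of
quadratic forms vanishing on $\ker\eta$. Given $\theta\in S^2T^*$, we say that
$\eta$ is \emph{noncharacteristic modulo $\theta$} if
\[
B^*N+\R\theta+\eta T^*=S^2T^*,
\]
and that $B$ is \emph{$\theta$-ordinary} if such an $\eta$ exists. For $\theta=0$
these are the previous notions. We set
\[
Z(B,\eta,\theta):=\{w\in N:\ B^*w\in\R\theta+\eta T^*\}.
\]
This space and the noncharacteristic property of $\eta$ depend only on
$B|_{S^2\ker\eta}$. They are therefore unchanged when $B$ is replaced by
$B+\eta^2w$, $w\in N$. If $\eta$ is noncharacteristic, $Z(B,\eta,0)$ is a line. If
$\eta$ is noncharacteristic modulo $\theta\notin\eta T^*$, then $Z(B,\eta,\theta)$
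is a plane. Taking $\eta=dx_n$, one sees that
\begin{equation}\label{inv}
\gamma(B+\eta^2w)=\gamma(B)\quad\mbox{for every }w\in Z(B,\eta,0).
\end{equation}

We recall some classical linear algebra (see \cite{BBG}). The tensor $\gamma(B)$ is
a linear function of the quadratic form $B^*B$ on $S^2T$. This linear function is
onto the curvature tensors and its kernel is $S^4T^*$. The kernel contains the
positive definite form
\begin{equation}\label{Q0}
Q_0(\sigma):=\int_{|\eta|=1}\sigma(\eta,\eta)^2\,d\eta.
\end{equation}
Thus the linear functions of $\gamma(B)$ are the functions
$S^{ijkl}B_{ij}\cdot B_{kl}$ with $S$ in
\begin{equation}\label{S}
\mc S:=\ker(S^2S^2T\to S^4T)=\ker(S^2T\otimes S^2T\to S^3T\otimes T),
\end{equation}
where the arrows are symmetrizations and the equality follows from Pieri's rule.

\begin{lem}\label{codim}
The forms which are not ordinary make up an algebraic set of codimension larger
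than $n$.
\end{lem}

\pf{Lemma \ref{codim}}
Fix two independent covectors $\eta_0,\eta_1$. If $B$ is not ordinary, the pencil
$\sigma\mapsto\sigma(\eta_0+t\eta_1,\cdot)$ is not injective on $\ker B$ for any
$t$. It then has a polynomial null vector $\sigma_0+\dots+t^k\sigma_k$. If $k$ is
minimal, the $\sigma_i$ are linearly independent by Kronecker's theory of pencils
\cite[Chapter XII]{Gan}. The polynomials of degree at most $k$ with
$\sigma(t)\in S^2\ker(\eta_0+t\eta_1)$ form a space of dimension at most
$s_{n-2}+km$, as one sees by evaluating at $t=0$ and using induction on $k$. Each of
them with independent coefficients imposes $(k+1)p$ linear conditions on $B$. The
codimension is therefore at least $(k+1)p-(s_{n-2}+km-1)=n+1+k$.
\epf

\begin{lem}\label{retract}
The map $\gamma$ is a submersion at every ordinary form. Moreover, for
$\xi\neq0$, there is a continuous map $(B,R)\mapsto\Pi_\xi(B,R)$, defined for all
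curvature tensors $R$ and all $B$ having $\xi$ as a noncharacteristic covector,
such that $\xi$ is noncharacteristic for $\Pi_\xi(B,R)$ and
\[
\gamma(\Pi_\xi(B,R))=R,\qquad \Pi_\xi(B,\gamma(B))=B.
\]
\end{lem}

\pf{Lemma \ref{retract}}
Let $\xi=dx_n$, $H=\ker\xi$ and $i,j,k<n$. Let $B_H$ be the restriction of $B$ to
$S^2H$, $Q:=B_H^*B_H$, and let $Q_1$ be the image of $R|_H-\gamma(B_H)$ under a fixed
linear lift to quadratic forms on $S^2H$. With $Q_0$ taken on $H$ and a large fixed
constant $c$, the form $Q':=Q+Q_1+c|Q_1|Q_0$ is positive definite. We replace $B_H$
by $B_HQ^{-1/2}Q'^{1/2}$. Next, the equations
$B_{ik}\cdot B_{jn}-B_{jk}\cdot B_{in}=R_{ijkn}$ are linear in $(B_{in})$, and they
form a surjective system because $B_H$ is injective. We project $(B_{in})$
orthogonally on their solutions. Finally we do the same for $B_{nn}$ and the
equations $B_{ij}\cdot B_{nn}=R_{injn}+B_{in}\cdot B_{jn}$. This defines $\Pi_\xi$.
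The same triangular structure shows that $d\gamma$ is onto.
\epf

\begin{rem}\label{proj}
Near a compact set of ordinary solutions of \eqref{gauss}, Lemma \ref{retract}
gives a continuous projection on the solutions. Consider a homotopy of fields of
forms which, over a closed subset of $M$, stays close to such a compact set and has
solutions as its ends. After a small modification with fixed ends, it consists of
ordinary solutions over that subset.
\end{rem}

The next lemma turns one noncharacteristic covector into any other one.

\begin{lem}\label{tower}
Let $\mc K$ be a compact set of forms for which $\xi$ is noncharacteristic, let
$\zeta\neq0$ and $\theta:=\zeta^2$. There exist covectors $\eta_1,\dots,\eta_m$ not
parallel to $\zeta$, positive numbers $\Lambda_1,\dots,\Lambda_m$ and open sets of
forms $\mc U_k^0\subset\mc U_k^\theta$ $(0\leqslant k\leqslant m)$ such that:
\begin{enumerate}
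\item $\mc K\subset\mc U_0^0$, and $\zeta$ is noncharacteristic on $\mc U_m^\theta$.
\item If $\vartheta\in\{0,\theta\}$ and $B\in\mc U_{k-1}^\vartheta$, then $\eta_k$ is
noncharacteristic modulo $\vartheta$, and $B+\eta_k^2w\in\mc U_k^\vartheta$ for all
$w\in Z(B,\eta_k,\vartheta)$ with $|w|\geqslant\Lambda_k$.
\end{enumerate}
\end{lem}

\pf{Lemma \ref{tower}}
We identify $B$ with its graph $\{(w,B^*w)\}$, a point of the Grassmannian of
$p$-planes in $N\oplus S^2T^*$. Let $\pi_1,\pi_2$ be the two projections. For any
$p$-plane $\Gamma$, we call $\eta$ noncharacteristic modulo $\vartheta$ if
$\pi_2\Gamma+\R\vartheta+\eta T^*=S^2T^*$. This is an open condition.

We construct compact sets $\mc K_k^0\subset\mc K_k^\theta$ such that, for
$\Gamma\in\mc K_k^\vartheta$, the covector $\eta_k$ is noncharacteristic modulo
$\vartheta$ and
\begin{equation}\label{ker}
\Gamma\cap\ker\pi_1=\{0\}\oplus\Span(\eta_1^2,\dots,\eta_k^2).
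\end{equation}
We start from $\eta_0:=\xi$ and $\mc K_0^\vartheta:=\mc K$. Choose $\eta_k$ so close
to $\eta_{k-1}$ that it is noncharacteristic modulo $\vartheta$ on
$\mc K_{k-1}^\vartheta$ for both values of $\vartheta$. We take its coordinates
algebraically independent over the field generated by those of
$\zeta,\eta_1,\dots,\eta_{k-1}$. As $k\leqslant m$, the forms
$\theta,\eta_1^2,\dots,\eta_{k-1}^2$ are then independent modulo $\eta_kT^*$. Hence
$\pi_1$ is injective on
\[
\widetilde Z(\Gamma):=\{z\in\Gamma:\ \pi_2z\in\R\vartheta+\eta_kT^*\},
\qquad\Gamma\in\mc K_{k-1}^\vartheta,
\]
and these spaces form a vector bundle near $\mc K_{k-1}^\vartheta$. Let
$\mc K_k^\vartheta$ be the compact set of all the planes
\begin{equation}\label{lim}
\{z'\in\Gamma:\ \pi_1z'\perp\pi_1z\}\oplus\R(0,\eta_k^2),\qquad
\Gamma\in\mc K_{k-1}^\vartheta,\quad z\in\widetilde Z(\Gamma),\quad|z|=1.
\end{equation}
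They satisfy \eqref{ker}. The covector $\eta_k$ is noncharacteristic modulo
$\vartheta$ for them, because the discarded vector $z$ has
$\pi_2z\in\R\vartheta+\eta_kT^*$.

Suppose that $B_j\to\Gamma\in\mc K_{k-1}^\vartheta$, that
$w_j\in Z(B_j,\eta_k,\vartheta)$ and that $|w_j|\to\infty$. The graph of
$B_j+\eta_k^2w_j$ is $\{(v,B_j^*v+(v\cdot w_j)\eta_k^2)\}$. Along a subsequence it
converges to \eqref{lim}, where $z$ is the limit of the normalized vectors
$(w_j,B_j^*w_j)$. Hence, given a neighbourhood $\mc U_k^\vartheta$ of
$\mc K_k^\vartheta$, item 2 holds for a small neighbourhood $\mc U_{k-1}^\vartheta$ of
$\mc K_{k-1}^\vartheta$ and a large $\Lambda_k$. Finally $\eta_1^2,\dots,\eta_m^2$ span
$S^2T^*$ modulo $\zeta T^*$, so $\zeta$ is noncharacteristic near $\mc K_m^\theta$ by
\eqref{ker}. We conclude by descending induction on $k$.
\epf

Let $\nu_\eta(B)\in Z(B,\eta,0)$ be the cross product of the images under $B$ of a
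fixed basis of $S^2\ker\eta$. It vanishes exactly when $\eta$ is characteristic. We
call \emph{shear} the map
\[
S_\eta(\tau)B:=B+\tau\,\eta^2\nu_\eta(B).
\]
This is a flow in $\tau$, which preserves $\gamma$ and the set of ordinary forms. On
$M$, the covector $\eta$ will be constant in a coordinate ball, and $\tau$ will be a
continuous function with compact support in this ball. We write $B\sim B'$ over a
set if the two fields are homotopic through ordinary solutions of \eqref{gauss}
over this set. The following lemma is proved in the manner of the orbit theorem
\cite{Sus}.

\begin{lem}\label{shear}
If $B\sim B'$ over a compact set $E$, then a finite composition of shears maps $B$
to $B'$ over $E$.
\end{lem}

\pf{Lemma \ref{shear}}
\emph{Step 1.} Call $B$ \emph{general} if its complex characteristic covectors,
namely the $\eta$ such that $\sigma(\eta,\cdot)=0$ for some nonzero
$\sigma\in\ker B\otimes\mathbb C$, form a set of codimension at least two. For
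surjective $B$, this is a Zariski open condition on the $p$-plane $B^*N$. It holds
when $\ker B$ consists of the traceless diagonal matrices, since two coordinates of
$\eta$ must then vanish. In this example $B^*N$ is spanned by squares of covectors
$(\pm1,\dots,\pm1)$. So the condition holds near
$\Span(\eta_1^2,\dots,\eta_p^2)$ whenever the $\eta_k$ have algebraically independent
coordinates. For $\vartheta=0$, the proof of Lemma \ref{tower} can be continued up to
$k=p$. Hence every ordinary form is mapped to a general one by finitely many shears.

\emph{Step 2.} If $B$ is general, the vectors $\eta^2\nu_\eta(B)$ span
$\ker d\gamma(B)$. Indeed, let $\Theta\in S^2T\otimes N$ annihilate them. For real
noncharacteristic $\eta$, and then for complex ones by Zariski density, we have
$\Theta(\eta,\eta)=B\sigma(\eta)$ for a unique $\sigma(\eta)\in S^2\ker\eta$. The map
$\sigma$ is homogeneous of degree two and holomorphic outside a set of codimension
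two. By Hartogs' theorem, $\sigma^{kl}(\eta)=S^{ijkl}\eta_i\eta_j$, and $S\in\mc S$ by
\eqref{S}. Thus $\Theta$ is the differential of
$\frac12S^{ijkl}B_{ij}\cdot B_{kl}$, and it vanishes on $\ker d\gamma(B)$.

\emph{Step 3.} By Steps 1 and 2, at any ordinary form the generators of the flows
$G^{-1}S_\eta(\tau)G$, where $G$ is a product of shears, span $\ker d\gamma$. Let
$(B_t)$ be the given homotopy. By compactness, finitely many such flows, cut off in
$x$, span $\ker d\gamma$ at every $B_t(x)$, $x\in E$. We apply the implicit function
theorem to their composition, taking the times orthogonal to the kernel of its
differential. For $|t-t'|$ uniformly small, this maps $B_t$ to $B_{t'}$ with times
depending continuously on $x\in E$. It remains to extend these times to $M$ and to
subdivide $[0,1]$.
\epf

\section{Proof of Theorem \ref{th1}}
\subsection{Strategy: the fictitious control}

We make a short embedding isometric on one ball after another. In each ball we have
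to add to $g_u$ several tensors $b_0\zeta^2$, where $b_0\geqslant0$ and $\zeta$ is a
constant covector. Let $g_0$ be the metric before one of these additions. We proceed
as follows.

\begin{itemize}
\item[(i)] \textbf{Problem with a fictitious control.}
Find an embedding $u$ and a function $b\geqslant0$ such that
\begin{equation}\label{fict}
g_u+b\,\zeta^2=g_0
\end{equation}
and such that $\zeta$ is noncharacteristic on the supports of $b$ and $b_0$. The
additional unknown $b$ lets $B_u$ oscillate in the plane $Z(B_u,\eta,\zeta^2)$ instead
of the line $Z(B_u,\eta,0)$. In a plane, a loop with zero mean can stay far from the
origin, and this is what Lemma \ref{tower} requires. See Section \ref{sec:reset}.

\item[(ii)] \textbf{Algebraic problem.}
Once $\zeta$ is noncharacteristic, eliminate the control by adding
$(b+b_0)\zeta^2$ to $g_u$. This rests on the solvability of an underdetermined
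linear system with no integration in $x$. See Sections \ref{sec:solv} to
\ref{sec:corr}.

\item[(iii)] \textbf{Conclusion.}
Step (i) needs one noncharacteristic covector on the whole ball to start with.
Condition \ref{cond} provides it. See Section \ref{sec:concl}.
\end{itemize}

All our modifications of $u$ come with a path of immersions, along which we
transport the identification of the normal bundle with $N$. For
$\mc C^1$-close immersions the path is the segment.

\subsection{Algebraic solvability of the linearized problem}\label{sec:solv}

We work in coordinates where $\eta=dx_n$. Until the end of Section \ref{sec:corr},
the indices $i,j$ on tensors and derivatives are smaller than $n$, and subscripts on
maps denote derivatives. Let $s\in\mathbb T:=\R/2\pi\mathbb Z$. We denote by
$\av\cdot$ the mean in $s$ and by $\partial_s^{-1}$ the primitive with zero mean. For
a smooth symmetric tensor $\theta$ and $(w,c)\in\R^q\times\R$, put
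\[
\mc A(w,c):=(u_i\cdot w,\ 2u_{ij}\cdot w-c\,\theta_{ij}).
\]
The map $(w,c)\mapsto(\mc A(w,c),u_n\cdot w)$ is onto exactly when $u$ is an
immersion and $\eta$ is noncharacteristic modulo $\theta$. A smooth vector field $w$
is \emph{admissible} if it comes with a smooth function $c_w$ such that
$\mc A(w,c_w)=0$. Bounds on $w$ are understood to include $c_w$.

We consider amplitudes of the form $a=a_0\exp(-1/f)$ on $O:=\{f>0\}$ and $a=0$
elsewhere, where $a_0>0$ and $f$ are smooth and $\overline O$ is compact in the
chart. A \emph{profile} is a triple of admissible fields $V(x,s)$, $\nu(x)$, $e(x)$
such that $V$ and $c_V$ have zero mean and
\begin{equation}\label{prof}
|u_n+aV_s|^2=|u_n|^2+a^2,\qquad u_n\cdot\nu=0,\qquad u_n\cdot e=1,\qquad
J:=1+a\,e\cdot V_s>0.
\end{equation}
Put $\bn:=\nu-aJ^{-1}(\nu\cdot V_s)e$, and let $\Delta(x)$ be the Gram determinant in
$L^2(\mathbb T)$ of the $n+2$ functions
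\begin{equation}\label{indep}
1,\qquad J^{-1}\nu\cdot V_s,\qquad V\cdot\bn,\qquad V_i\cdot\bn\quad(i<n).
\end{equation}
Their linear independence plays the role of \cite[Condition 1.1]{DL}. A function $h$
depending on a large parameter $\mu$ is \emph{moderate} if
$|\partial_x^\alpha\partial_s^kh|\leqslant C_{\alpha,k}\mu^{1+|\alpha|}$ for all
$\alpha,k$.

\begin{lem}\label{formal}
There exists $A=A(n)$ with the following property. Let $\lambda:=\mu^A$. Assume that
$u$, $\theta$, $f$, $a_0$, $d\log a_0$, a right inverse of $\mc A$, $V$, $\nu$, $e$,
$1/J$, $1/\Delta$ and $\lambda\av{V_i\cdot V_s}$ are moderate on $O$. Then for every
$L\geqslant1$ there is a smooth pair $(U,c)$ with compact support in
$O\times\mathbb T$ such that
\begin{equation}\label{est}
|\partial_x^\alpha\partial_s^k(U-aV,c-ac_V)|\leqslant
C(a+\lambda^{-L})\lambda^{-1/2+|\alpha|/10},
\end{equation}
and such that $u':=u+\lambda^{-1}U(x,\lambda x_n)$ and
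$\beta:=\lambda^{-1}c(x,\lambda x_n)$ satisfy
\[
|g_{u'}+\beta\theta-g_u-a^2\eta^2|\leqslant C\lambda^{-L}.
\]
The constants depend only on $L$, $\alpha$, $k$ and the constants in the assumptions.
\end{lem}

\pf{Lemma \ref{formal}}
We first work on $O':=\{a>\lambda^{-L-2}\}$. There $1/f\leqslant C\mu$, hence
$|\partial^\alpha a|\leqslant Ca\mu^{4|\alpha|}$. We write $h=O_a(t)$ if the
derivatives $\partial_x^\alpha\partial_s^k$ of $a^{-1}(h-\av h)$ and of $a^{-2}\av h$
are bounded by $Ct\mu^{4|\alpha|}$. Up to a fixed power of $\mu$, this class is stable
under differentiation and under multiplication by moderate functions of $x$. The
product of an $O_a(t)$ and an $O_a(t')$ is $O_a(\mu tt')$.

\emph{Step 1: the equations.} Let $P(x,s)$ be the tensor
$g_{u'}+\beta\theta-g_u-a^2\eta^2$, computed with $\partial_n+\lambda\partial_s$ in
place of $\partial_n$. For $z=(U,c)$ we set
\[
F(z):=\big(\lambda P_{ij},\ P_{in}-\av{P_{in}},\ P_{nn},\ \lambda\av{P_{in}}\big)
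=F_0(z)+\lambda^{-1}F_1(z),
\]
where $F_1$ is a sum of linear and quadratic terms in $z$ and its first derivatives,
possibly averaged, and
\[
F_0(z)=\begin{pmatrix}
u_i\cdot U_j+u_j\cdot U_i+c\,\theta_{ij}\\
u_i\cdot U_s\\
2u_n\cdot U_s+|U_s|^2-a^2\\
\av{U_i\cdot(u_n+U_s)+u_i\cdot U_n+c\,\theta_{in}}
\end{pmatrix}.
\]
At $z^0:=(aV,ac_V)$ we have $F_0(z^0)=(0,0,0,a^2\av{V_i\cdot V_s})$. Let
$\mc L:=dF_0(z^0)$.

\emph{Step 2: a right inverse of $\mc L$.} Consider a source term
$(h_{ij},h_i',h,h_i'')=O_a(t)$, where $h_i'$ has zero mean and $h_i''$ does not depend
on $s$. With $k_i:=\partial_s^{-1}h_i'$, the first two equations follow from
\[
u_i\cdot\dot U=k_i,\qquad
2u_{ij}\cdot\dot U-\dot c\,\theta_{ij}=\partial_ik_j+\partial_jk_i-h_{ij},
\]
which we solve with the right inverse of $\mc A$. After subtraction, we are left with
a source term of the same class, which we write $(0,0,2h,2h_i)$. We look for
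$\dot z=(a\Psi,ac_\Psi)$, where $\Psi$ is a combination of $e$ and $\nu$ with
coefficients of zero mean. The first two components of $\mc L\dot z$ then vanish.
Since $(u_n+aV_s)\cdot e=J$ and $(u_n+aV_s)\cdot\bn=0$, the third equation holds if
\[
\Psi_s=\frac{h}{aJ}\,e+\psi\,\bn
\]
for some scalar function $\psi(x,s)$. This defines $\Psi$ provided that
\begin{equation}\label{mom1}
\av\psi=0,\qquad\av{\psi J^{-1}\nu\cdot V_s}=a^{-2}\av{h/J}.
\end{equation}
No negative power of $a$ is lost here, because $1/J=1-aJ^{-1}e\cdot V_s$. An
integration by parts in $s$ shows that the last component of $\mc L\dot z$ is
\[
-\partial_i\av{a^2V\cdot\Psi_s}+2\av{a\,\partial_i(aV)\cdot\Psi_s}.
\]
It equals $2h_i$ if
\begin{equation}\label{mom2}
\av{V\cdot\Psi_s}=0,\qquad\av{V_i\cdot\Psi_s}=a^{-2}h_i.
\end{equation}
Conditions \eqref{mom1} and \eqref{mom2} prescribe the scalar products of $\psi$ with
the functions \eqref{indep}. We solve them in the span of these functions. We have
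thus built a linear operator $\mc M$ with
\[
\mc L\circ\mc M=Id,
\]
which is local in $x$ and loses only a fixed power of $\mu$ in the classes $O_a$.

\emph{Step 3: iteration.} Put $z^{k+1}:=z^k-\mc MF(z^k)$. Since $F$ is quadratic,
$F(z^{k+1})$ is the sum of $(\mc L-dF(z^k))\mc MF(z^k)$ and of a term quadratic in
$\mc MF(z^k)$. By induction, if $A$ is large enough in terms of $n$ only,
\[
z^k-z^0=O_a(\lambda^{-2/3}),\qquad F(z^k)=O_a(\lambda^{-3/4-k/2}).
\]
We stop at $k\geqslant2L$. We then multiply $z^k$ by $\chi(\lambda^{L+2}a)$, where
$\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. Where
$a\leqslant3\lambda^{-L-2}$, both required estimates hold because all the terms are
small.
\epf

Let us explain how profiles are obtained. Take one or two admissible orthonormal
normal fields, the first of which is $\nu$. Take an admissible field $e$ orthogonal
to them with $u_n\cdot e=1$. Let $Y(x,s)$ be a combination of these normal fields
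such that, with $\kappa:=a^2|e|^2$,
\begin{equation}\label{Y}
\av Y=0,\qquad\av{|Y_s|^2}=1,\qquad\kappa\,(\max_s|Y_s|^2-1)\leqslant\tfrac12.
\end{equation}
We set
\begin{equation}\label{V}
J:=\sqrt{1+\kappa(1-r^2|Y_s|^2)},\qquad
V:=rY+a\,\partial_s^{-1}\Big(\frac{1-r^2|Y_s|^2}{1+J}\Big)e,
\end{equation}
where $r(x)$ is chosen so that the fraction, which equals $(J-1)/\kappa$, has zero
mean. This mean has a negative derivative in $r$. It is nonnegative at
$r=1/\max_s|Y_s|$, and it is nonpositive at $r=1$ by Jensen's inequality. Hence $r$
is a smooth function of $(x,\kappa)$, equal to $1$ at $\kappa=0$. A direct
computation gives \eqref{prof}, with $J\geqslant1/\sqrt2$. If $Y$ is odd in $s$, so is
$V$, and then $\av{V_i\cdot V_s}=0$.

\subsection{Exact solutions}

Fix a background metric and a smooth tensor $\theta$. For $w\in\R^q$, $c\in\R$ and
$\xi\in T^*_xM$, let
\[
\mc B_\eta(w,c,\xi):=(du\cdot w,\ 2\nabla^2u\cdot w-c\,\theta-\eta\xi)
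\in T_x^*M\oplus S^2T_x^*M.
\]
Let $\varrho(u)$ be the minimum over $x$ of the maximum over $|\eta|=1$ of the least
singular value of $\mc B_\eta^*$. It is a Lipschitz function of $u\in\mc C^2$, which
is positive exactly on the $\theta$-ordinary immersions.

\begin{prop}\label{exact}
Let $g'$ range over a set of metrics which is bounded in $\mc C^\infty$ and uniformly
positive. For every $k\geqslant2$ there exist $K$ and $\mu_0$ such that the following
holds. If $\mu\geqslant\mu_0$ and $z=(u,\beta)$ is smooth with
\begin{equation}\label{hyp}
\|z\|_{\mc C^l}\leqslant\mu^{l+1}\ \ (l\leqslant2K),\qquad
\varrho(u)\geqslant\mu^{-1},\qquad
\|g'-g_u-\beta\theta\|_{\mc C^0}\leqslant\mu^{-K},
\end{equation}
then there is a smooth $z'=(u',\beta')$ with $g_{u'}+\beta'\theta=g'$,
$\varrho(u')>0$ and $\|z'-z\|_{\mc C^k}\leqslant\mu^{-2}$.
\end{prop}

\pf{Proposition \ref{exact}}
\emph{Step 1: one stage.} We claim that there is an exponent $A'$, depending only on
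$M$, with the following property. If $K$ is large and $\mu\geqslant\mu_0(K)$, then for
every $L$ we can pass from \eqref{hyp} to a smooth $z'$ such that
\begin{equation}\label{stage}
\|z'\|_{\mc C^l}\leqslant C\mu^{A'(l+1)},\qquad
\|z'-z\|_{\mc C^k}\leqslant C\mu^{A'(k+1)-K/4},\qquad
\|g'-g_{u'}-\beta'\theta\|_{\mc C^0}\leqslant C\mu^{-L}
\end{equation}
for all $l$ and all $k\leqslant K$. The constants may depend on $K,L,l$, but the
exponents $A_1,A_2,A'$ do not. We may assume that $L\geqslant K$.

Nash's smoothing operators \cite{Nash56} at scale $\mu^{-2}$ give $\tilde z$ with
$\|\tilde z-z\|_{\mc C^l}\leqslant C\mu^{2l+1-2K}$ for $l\leqslant2K$, and
$\|\tilde z\|_{\mc C^l}\leqslant C\mu^{2l+1}$ for all $l$. By interpolation, the error
$h:=g'-g_{\tilde u}-\tilde\beta\theta$ satisfies
$\|h\|_{\mc C^l}\leqslant C\mu^{3l-K}$. Put $\delta:=\mu^{-K/2}$ and replace
$\tilde z$ by $(\sqrt{1-\delta}\,\tilde u,(1-\delta)\tilde\beta)$. The error becomes
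$\delta g''$, where $g'':=g'+(1-\delta)h/\delta$ is uniformly close to $g'$.

The function $\det(\mc B_\eta\mc B_\eta^*)$ is a polynomial of bounded degree in
$\eta$. Its supremum on the unit ball is therefore controlled by its supremum on any
smaller ball of fixed radius. Hence each such ball contains a covector for which the
least singular value is at least $\mu^{-A_1}$. At each point, we can thus choose
$s_n$ such covectors whose squares form a basis in which $g''$ has positive
coordinates, all with uniform bounds. We extend them as constants in a chart. Up to a
factor two, these properties persist on a ball of radius $\mu^{-A_2}$. We choose such
balls so that the concentric balls of half the radius cover $M$, and so that they
split into a bounded number of families of disjoint balls. A partition of unity built
from functions $\exp(-2/f)$ gives
\[
\delta g''=\sum a^2\eta^2.
\]
The amplitudes are of the type considered in Section \ref{sec:solv}, and each contains
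the factor $\sqrt\delta$.

We add these tensors by Lemma \ref{formal}, treating one family and one of the $s_n$
covectors at a time. At the centre of a ball there is a unit normal vector $w$ with
$\mc A(w,0)=0$, since $p>m$. Projecting $(w,0)$ on the kernel of
$(\mc A,u_n\cdot)$ and normalizing gives $\nu$ on the ball, if $A_2$ is large. We use
\eqref{V} with
\[
Y=\av{\phi_s^2}^{-1/2}\phi\,\nu,\qquad\phi=\sin s+\sum_{i<n}x_i\sin((i+1)s).
\]
For $a=0$ the functions \eqref{indep} span the same space as $1$, $\phi_s$, $\phi$ and
the $\sin((i+1)s)$, so they are uniformly independent. Each application of the lemma
raises the current parameter $\mu$ to a fixed power, and the number of applications
is bounded. For $K$ large, the factor $\sqrt\delta=\mu^{-K/4}$ dominates all these
powers. Therefore \eqref{Y}, the lower bound on $\Delta$ and the lower bounds on the
singular values persist throughout. Now \eqref{est} gives \eqref{stage}.

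\emph{Step 2: convergence.} Take $L=(A'+1)(K+2)$ and $K\geqslant4A'(k+1)+16$. For
$\mu\geqslant\mu_0(K)$ we get $\|z'-z\|_{\mc C^k}\leqslant\mu^{-3}$. Moreover $z'$
satisfies \eqref{hyp} with $\mu^{A'+1}$ in place of $\mu$, both for $K$ and for $K+1$.
We iterate, and we increase $K$ by one each time the current $\mu$ exceeds
$\mu_0(K+1)$. Then $\mu$ and $K$ tend to infinity. By \eqref{stage} the increments are
summable in every $\mc C^l$, and the limit has the required properties.
\epf

Applying Proposition \ref{exact} to $z=(u,0)$, with $k$ and $\mu$ tending slowly to
infinity, we obtain:

\begin{lem}\label{open}
If $u$ is $\theta$-ordinary and $h_l\to0$ in $\mc C^\infty$, then for large $l$ there
are $(u^l,\beta^l)\to(u,0)$ in $\mc C^\infty$ with $g_{u^l}+\beta^l\theta=g_u+h_l$.
\end{lem}

\subsection{Corrugations}\label{sec:corr}

We first eliminate a control in a noncharacteristic direction.

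\begin{prop}\label{large}
Let $u$ be an ordinary embedding and $X$ a compact subset of a coordinate ball. Let
$\eta$ be a constant covector which is noncharacteristic on $X$, and let
$b\in\mc C_c^\infty(\Int X)$ be nonnegative. Then there is an ordinary embedding $u'$,
arbitrarily $\mc C^0$-close to $u$, with $g_{u'}=g_u+b\eta^2$. It is joined to $u$ by
immersions for which $\eta$ is noncharacteristic on $X$ and which are arbitrarily
$\mc C^2$-close to $u$ outside $\Int X$.
\end{prop}

\pf{Proposition \ref{large}}
Here $\theta=0$ and $\eta=dx_n$. Choose $\omega=\exp(-1/f)$ with
$\Supp b\subset O$ and $\overline O\subset\Int X$. By Lemma \ref{open} we may first
subtract $\delta\omega^2\eta^2$ from $g_u$, for a small $\delta>0$. It remains to add
$a^2\eta^2$, where $a=(\delta+b/\omega^2)^{1/2}\omega$.

Let $\nu$ be the normalization of $\nu_\eta(B_u)$. Let $y^0(s)$ be a smooth odd
periodic function such that $|y^0_s|\leqslant1$, $y_s^0=1$ on an interval
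$I\subset(0,\pi)$, and $\av{|y_s^0|^2}$ is close to $1$. Let
$\phi^0,\dots,\phi^{n-1}$ be nonzero bump functions with disjoint supports in $I$,
extended as odd functions, and put $\phi:=\phi^0+\sum_{i<n}x_i\phi^i$. We use
\eqref{V} with $Y$ proportional to $(y^0+\varepsilon\phi)\nu$. Then \eqref{Y} holds for
small $\varepsilon$.

Let us check that $\Delta>0$ on $\overline O$ for small $\varepsilon>0$. Write
$rY=\tilde r(y^0+\varepsilon\phi)\nu$. Since $y_s^0=1$ on the support of $\phi$, the
derivative of $\tilde r$ in $\varepsilon$ vanishes at $\varepsilon=0$. For
$\varepsilon=0$ and $s\in I$, the fields $V,V_i$ are affine in $s$, while $J$ and $\bn$
do not depend on $s$. The derivatives in $\varepsilon$ at $0$ are
\[
\dot V=\tilde r\phi\,\bn,\qquad(J^{-1}\nu\cdot V_s)^{\textstyle\cdot}=c\,\phi_s,\qquad
\dot\bn=-ac\,\phi_se,\qquad\mbox{with }c=\tilde rJ^{-1}+\kappa\tilde r^3J^{-3}>0.
\]
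Consider the last $n+1$ functions in \eqref{indep}, restricted to $I$, taken modulo
affine functions and divided by $\varepsilon$. They converge uniformly to
\[
c\,\phi_s,\qquad\tilde r|\bn|^2\phi+\ell_0\phi_s,\qquad
\tilde r|\bn|^2\phi^i+c_i\phi+\ell_i\phi_s,
\]
where $\ell_0,\ell_i$ are affine in $s$ and $c_i=c_i(x)$. Suppose that a linear
combination of these limits is affine. It is then zero, since it vanishes outside
the supports. Near $\Supp\phi^0$ it reads $c'\phi^0+\ell\phi^0_s=0$ with $\ell$ affine.
As $\phi^0$ is nonzero with compact support, this forces $c'=0$ and $\ell=0$. The
supports of the $\phi^i$ then show that the last $n-1$ coefficients vanish, and the
first two follow. Hence $\Delta>0$.

We fix $\varepsilon$ and apply Lemma \ref{formal} with $\lambda\to\infty$. Then $u'$,
$u'_i$ and $u'_{ij}$ converge uniformly to $u$, $u_i$ and $u_{ij}$, whereas $u_n'$ is
bounded and $e\cdot u_n'\geqslant1/2$ near $X$. Since $e$ is orthogonal to $u_i$ and
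$u_{ij}$, the vectors $u_i',u_n',u_{ij}'$ are uniformly independent on $X$. The same
holds along the segment from $u$ to $u'$. The other second derivatives are
$O(\lambda)$, so $\varrho(u')\geqslant\lambda^{-C}$ with $C$ independent of $L$. For
large $L$, Proposition \ref{exact} with $\mu=\lambda^{C+2}$ makes $u'$ exact by a
$\mc C^2$-small correction.

Finally, on a small ball of radius independent of $\lambda$, the differential $du'$
stays in a convex set of injective maps. So $u'$ is injective on such balls. Being
uniformly close to the embedding $u$, it is an embedding.
\epf

The second corrugation changes $B_u$ and keeps the metric, up to the control.

\begin{prop}\label{small}
Let $u$ be a $\theta$-ordinary embedding. Let $\eta$ be a constant covector which is
noncharacteristic modulo $\theta$ on an open subset $\Omega$ of a chart. Let $w(x,s)$
be a smooth combination of one or two admissible orthonormal normal fields on
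$\Omega$. Assume that $w$ has compact support in $\Omega\times\mathbb T$, is even in
$s$ and has zero mean. Then, for every $\varepsilon>0$ and every large $\lambda$,
there are a $\theta$-ordinary embedding $u'$ and a smooth function $\beta$ such that
$g_{u'}+\beta\theta=g_u$ and
\[
\|u'-u\|_{\mc C^1}+\|\beta\|_{\mc C^0}
+\|B_{u'}-B_u-\eta^2w(x,\lambda\eta\cdot x)\|_{\mc C^0}\leqslant\varepsilon.
\]
\end{prop}

\pf{Proposition \ref{small}}
We may assume that $\eta=dx_n$ and that $w$ is a trigonometric polynomial in $s$ of
degree less than some $k$. Choose $\omega=\exp(-1/f)$, positive on the support of $w$,
with $\overline O\subset\Omega$. For a small $\delta>0$, set
\[
\phi:=\cos(ks)+\sum_{i<n}x_i\cos((k+i)s),\qquad
W:=\omega^{-1}\partial_s^{-2}w+\delta\phi\,\nu,\qquad\alpha:=\av{|W_s|^2}^{1/2}.
\]
We take $Y:=W/\alpha$ and $a:=\lambda^{-1}\alpha\omega$. By Lemma \ref{open} we first
subtract $a^2\eta^2$ from $g_u$, modulo $\theta$. The new map tends to $u$ in
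$\mc C^\infty$ as $\lambda\to\infty$. We carry the admissible fields to it by
projection and orthonormalization.

As $\lambda\to\infty$, the functions \eqref{indep} tend to $1$, $Y_s\cdot\nu$,
$Y\cdot\nu$, $Y_i\cdot\nu$. Up to the factor $\delta/\alpha$, the harmonics of order at
least $k$ of the last $n+1$ of them are $\phi_s$, $\phi$, and $\cos((k+i)s)$ plus a
multiple of $\phi$. So $\Delta$ is bounded from below. Since $rY$ is even in $s$, it
does not contribute by itself to $\av{V_i\cdot V_s}$, which is therefore
$O(\lambda^{-1})$ in $\mc C^\infty$. Lemma \ref{formal} applies. By \eqref{est}, it
changes the map by $\lambda^{-2}(\omega W)(x,\lambda x_n)+o(1)$ in $\mc C^2$. In
particular $\eta$ stays uniformly noncharacteristic modulo $\theta$ on $\overline O$,
and Proposition \ref{exact} concludes the proof.
\epf

Along the boundary of a set which is allowed to move, the zero mean constraint
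disappears.

\begin{lem}\label{wiggle}
Let $u$ be a $\theta$-ordinary embedding, $X$ a compact set and $\Omega$ an open
neighbourhood of $\partial X$. Let $w_0$ be a smooth section of $Z(B_u,\eta,0)$, with
compact support in the part of a coordinate ball where the constant covector $\eta$
is noncharacteristic. For every $\varepsilon>0$ there exist
\begin{itemize}
\item a compact set $X'\subset X\cup\Omega$ with $X\subset\Int X'$,
\item a function $\psi\in\mc C_c^\infty(\Omega\setminus X)$ with $|\psi|\leqslant1$ and
$\psi=1$ near $\partial X'$,
\item a pair $(u',\beta)$ as in Proposition \ref{small}, with $\psi w_0$ in place of
$w(x,\lambda\eta\cdot x)$.
\end{itemize}
\end{lem}

\pf{Lemma \ref{wiggle}}
Let $y$ be a smooth function equal to $-2$ near $X$ and to $2$ outside a compact
subset of $X\cup\Omega$. Let $\chi_0:\R\to[0,1]$ be smooth and equal to $1$ near $0$.
We take its support in $(-\frac12,\frac12)$ and so small that
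$\chi(x,s):=\chi_0(y(x)-\cos s)$ satisfies $\av\chi\leqslant1/2$. Put
\[
\widetilde\psi:=\frac{\chi-\av\chi}{1-\av\chi}
\]
and apply Proposition \ref{small} to $w=\widetilde\psi w_0$. Let $\varphi$ be a smooth
function on $M$ equal to $\eta\cdot x$ near $\Supp w_0$. Then
$\psi:=\widetilde\psi(x,\lambda\varphi)$ and $X':=\{y\leqslant\cos(\lambda\varphi)\}$
have the required properties.
\epf

\subsection{Resolution of the problem with a fictitious control}\label{sec:reset}

Fix a compact set $E\subset M$, and a coordinate ball with an orthonormal
trivialization of $N$. The sets $X$ below are compact subsets of this ball. A
\emph{path for $(u,X)$} is a continuous family $(B_t)_{t\in[0,1]}$ of fields of forms
on $M$ such that
\begin{itemize}
\item $B_0=B_u$, and $B_1\sim\widehat B$ over $M$;
\item every $B_t$ is an ordinary solution of \eqref{gauss} over $E\setminus\Int X$.
\end{itemize}
We say that $(u,X,\xi)$ is \emph{prepared} if $u$ is an ordinary embedding and if, for
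some path, the constant covector $\xi$ is noncharacteristic for every $B_t$ on $X$.
By Remark \ref{proj}, this property is preserved by $\mc C^2$-small changes of $u$
which modify $g_u$ only on a compact subset of $\Int X$.

\begin{prop}\label{reset}
Let $(u,X,\xi)$ be prepared, let $\zeta\neq0$ be any constant covector, and let
$b_0\in\mc C_c^\infty(\Int X)$ be nonnegative. Then there is a prepared triple
$(u',X',\zeta)$ such that $X\subset X'$, $g_{u'}=g_u+b_0\zeta^2$, and $u'$ is
arbitrarily $\mc C^0$-close to $u$.
\end{prop}

\pf{Proposition \ref{reset}}
Let $g_0:=g_u$ and $\theta:=\zeta^2$. We apply Lemma \ref{tower} to
$\mc K=\{B_t(x):x\in X,\ t\in[0,1]\}$. By induction on $k$, we construct an embedding
$u$, a compact set $X$, a nonnegative $b\in\mc C_c^\infty(\Int X)$ and a path for
$(u,X)$ such that
\begin{itemize}
\item[(a)] \eqref{fict} holds and $u$ is $b\theta$-ordinary;
\item[(b)] $B_t(x)\in\mc U_k^\theta$ on $X\times[0,1]$, and $B_t(x)\in\mc U_k^0$ on
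$(\partial X\times[0,1])\cup(X\times\{1\})$.
\end{itemize}
For $k=0$ we take the given data and $b=0$. Assume (a) and (b) at rank $k-1$, and
write $\eta=\eta_k$, $\Lambda=\Lambda_k$. We will use the previous results with the
tensor $b\theta$. Their effect on $b$ is to multiply it by $1+\beta>0$.

\emph{Step 1: a frame.} Property (b) remains true with a compact neighbourhood $X^+$
of $X$ in place of $X$, and an open neighbourhood $\Omega^+\subset X^+$ of $\partial X$
in place of $\partial X$. The planes $Z:=Z(B_t(x),\eta,\theta)$ form a bundle over
$X^+\times[0,1]$. It is oriented, being the kernel of a surjection between trivial
bundles, and we regard it as a complex line bundle. Over
$(\Omega^+\times[0,1])\cup(X^+\times\{1\})$ it has the unit section
$\nu_\eta(B_t)/|\nu_\eta(B_t)|$. Trivialize $Z$ so that this section equals $1$ at
$t=1$. On $\Omega^+\times[0,1]$ the section has a continuous argument vanishing at
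$t=1$, which we cut off in $x$. We obtain a unit section $\nu$ of $Z$ over
$X^+\times[0,1]$ such that
\begin{equation}\label{nu}
\nu\in Z(B_t(x),\eta,0)\quad\mbox{on }
(\overline\Omega\times[0,1])\cup(X^+\times\{1\}),
\end{equation}
where $\Omega\subset\subset\Omega^+$ is a smaller neighbourhood of $\partial X$.

\emph{Step 2: the boundary.} We apply Lemma \ref{wiggle} with a field $w_0$ equal to
$\Lambda\nu|_{t=0}$ on $\Omega$. We get $X'\subset X^+$, a function $\psi$, and a new
pair $(u,b)$ which satisfies (a) and for which $B_u$ is as close as we wish to
$B_0+\Lambda\psi\eta^2\nu$.

\emph{Step 3: the interior.} The Bessel function
$\mc J(\alpha):=\av{\exp(\mathrm i\alpha\cos s)}$ decreases from $1$ to a value less
than $-1/3$ on some interval $[0,\alpha_1]$, with nonzero derivative inside. Let
$\alpha_*$ be the point of this interval where $\mc J=1/3$. Choose
$\alpha_0\in\mc C_c^\infty(\Int X')$ with values in $[0,\alpha_*]$, equal to $\alpha_*$
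near the closure of $X'\cap\{\psi\neq1\}$. The equation
$\mc J(\alpha)=\psi\mc J(\alpha_0)$ defines a smooth function $\alpha$ on $X'$, equal to
$\alpha_0$ where $\psi=1$. We set
\[
\ell_t(x,s):=\frac{\exp(\mathrm i(1-t)\alpha(x)\cos s)}{\mc J(\alpha_0(x))}
\quad\mbox{for }x\in X',\qquad\ell_t(x,s):=\psi(x)\quad\mbox{for }x\notin X'.
\]
Then $1\leqslant|\ell_t|\leqslant3$ on $X'$, $\ell_t=1$ near $\partial X'$, and $\ell_1$
is real. Moreover $\ell_0-\psi$ is even in $s$, has zero mean and is supported in
$\Supp\alpha_0$.

By Lemma \ref{open}, we subtract from $g_u$ a small nonnegative multiple of $\theta$
supported in $\Int X'$, so that the control $b$ becomes positive on $\Supp\alpha_0$.
The restriction of $B_u$ to $S^2\ker\eta$ is still close to that of $B_0$. Hence $\eta$
is noncharacteristic modulo $\theta$ on $X'$, and $Z(B_u,\eta,\theta)$ has a smooth
orthonormal frame close to $(\nu,\mathrm i\nu)|_{t=0}$. Where $b>0$, this frame is
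admissible for the tensor $b\theta$. We apply Proposition \ref{small} to the loop
whose complex coordinate in this frame is $\Lambda(\ell_0-\psi)$. The new pair $(u,b)$
satisfies (a), and $B_u$ is as close as we wish to $B_0'$, where
\[
B_t':=B_t+\Lambda\,\eta^2\,\ell_t(x,\lambda\eta\cdot x)\,\nu.
\]
By Lemma \ref{tower} and \eqref{nu}, the family $(B_t')$ satisfies (b) at rank $k$ on
$X'$. By \eqref{inv} and \eqref{nu}, it consists of ordinary solutions of
\eqref{gauss} over $E\setminus\Int X'$, and $B_1'\sim B_1$ over $M$. In each of these
statements, $B'_t$ ranges over a compact set which does not depend on the
frequencies, because $|\ell_t|\leqslant3$. Finally $g_u=g_0$ outside
$\Supp b\subset\Int X'$. By Remark \ref{proj}, a short homotopy from $B_u$ to $B_0'$
followed by $(B_t')$ is a path for $(u,X')$ satisfying (b). This completes the
induction.

\emph{Step 4: elimination of the control.} At rank $m$, the covector $\zeta$ is
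noncharacteristic on $X$ along the whole path. Outside $X$ we have $b=0$, so $u$ is
ordinary by (a). Thus $(u,X,\zeta)$ is prepared. We add $(b+b_0)\zeta^2$ to $g_u$ by
Proposition \ref{large}. The immersions joining the two maps, together with Remark
\ref{proj}, show that the new triple is prepared.
\epf

\subsection{Conclusion}\label{sec:concl}

We will use the convex integration theorem (\cite[Section 2.4.3]{Gro86}, see also
\cite{Spr}) in the following form. Let $\mc R$ be an open and ample relation of order
two. Consider a formal solution near a compact set, whose part of order at most one
is $j^1u$ and which equals $j^2u$ near a closed set. Then it is homotopic to the
$2$-jet of a smooth solution, through formal solutions which are fixed near that
closed set and whose parts of order at most one are arbitrarily close to $j^1u$.

We take for $\mc R$ the independence of the $q-1$ vectors $u_1,\dots,u_n$ and
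$u_{ij}$, $i\leqslant j<n$. It expresses that $u$ is an immersion for which $dx_n$ is
noncharacteristic. This relation is ample. Indeed, in a principal subspace
$\{\nabla^2u+\eta^2w:w\in\R^q\}$, at most one of these vectors varies after a linear
change of $x_1,\dots,x_{n-1}$. The trace of $\mc R$ is therefore empty, or everything,
or the complement of an affine subspace of codimension two.

\pf{Theorem \ref{th1}}
We cover $M$ by finitely many closed balls. Each of them is chosen inside a coordinate
ball on which $\xi=dx_n$ is noncharacteristic for $\widehat B$. For a union $E$ of some
of these closed balls, consider the property
\begin{itemize}
\item[$(H_E)$] $u$ is an ordinary embedding, $g-g_u$ vanishes on $E$ and is positive
definite outside $E$, and $B_u\sim\widehat B$ over $E$.
\end{itemize}
Since $q\geqslant2n+1$, Lemma \ref{codim} and transversality show that a generic
small perturbation of the given short map satisfies $(H_\emptyset)$. It suffices to
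pass from $(H_E)$ to $(H_{E\cup E_0})$, where $E_0$ is one more ball, by an arbitrarily
$\mc C^0$-small modification. The sets $X$ in Steps 1 and 2 stay in a fixed compact
subset of the coordinate ball of $E_0$.

\emph{Step 1: preparation of the boundary.} By Lemma \ref{shear},
\[
\widehat B=S_{\eta_l}(\tau_l)\cdots S_{\eta_1}(\tau_1)B\quad\mbox{over }E,
\qquad\mbox{where }B:=B_u.
\]
Starting from $X=E_0$, we apply Lemma \ref{wiggle} with $\theta=0$ once for each shear.
At the $k$-th step, $w_0$ approximates $\tau_k\nu_{\eta_k}(B_u)$ for the current map
$u$. This is possible since this field vanishes where $\eta_k$ is characteristic. We
choose $\Omega$ inside the set where all the previous functions $\psi$ equal $1$. We
obtain a compact neighbourhood $X$ of $E_0$ and an ordinary embedding $u$ with the
same metric, such that $B_u$ is arbitrarily close to
\[
S_{\eta_l}(\psi_l\tau_l)\cdots S_{\eta_1}(\psi_1\tau_1)B,\qquad
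|\psi_k|\leqslant1,\quad\psi_k=1\mbox{ near }\partial X.
\]
We deform the $\psi_k$ linearly to $1$ and use Remark \ref{proj}. This gives
$B_u\sim\widehat B$ over $E$, by a homotopy which stays arbitrarily close to
$\widehat B$ on $E\cap\partial X$.

\emph{Step 2: preparation of the interior.} Let $\Omega$ be a neighbourhood of
$E\cap\partial X$ such that $B_u$ is close to $\widehat B$ on $\overline\Omega$. Let
$\chi\in\mc C_c^\infty(\Int X)$ be nonnegative, and positive on
$(E\cap X)\setminus\Omega$. By Lemma \ref{open} we subtract a small multiple of
$\chi g$ from $g_u$. Now $g-g_u$ is positive definite on a compact neighbourhood $X_1$
of $X\setminus\Omega$. By Remark \ref{proj}, the homotopy of Step 1 is still available
over $E\setminus\Int X$.

Let $\widetilde B$ be a field defined near $X$, close to $\widehat B$, and equal to
$B_u$ near $\overline\Omega$. Replacing $B_u$ by $\widetilde B$ in $j^2u$ gives a formal
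solution of $\mc R$. Convex integration yields a $\mc C^1$-small perturbation of $u$
near $X$ which vanishes on $\Omega$. We multiply it by a fixed cut-off function
supported in $X_1$ and equal to $1$ near $X\setminus\Omega$. The new map $u'$ is an
embedding, it is strictly short on $X_1$, and $\xi$ is noncharacteristic on $X$. Its
non-ordinary points form a compact subset of $X_1\setminus X$, which does not meet
$E$. By Lemma \ref{codim} we remove them by a small generic perturbation supported
away from $E\cup X$.

The triple $(u',X,\xi)$ is prepared. To see it, first deform $B_{u'}$ to
$\widetilde B$ over $X$ along the formal solutions, without moving over
$E\setminus\Int X$. Then follow the homotopy of Step 1 over $E\setminus\Int X$. It
extends over $X$ to a homotopy from $\widetilde B$ to $\widehat B$ inside a small convex
neighbourhood of $\widehat B$. Finally extend the whole family to $M$, with ends
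$B_{u'}$ and $\widehat B$, by Tietze's theorem. We write again $u$ for $u'$.

\emph{Step 3: addition of the metric.} Let $h:=g-g_u$. Choose
$\chi_1\in\mc C_c^\infty(\Int X)$ with values in $[0,1]$ and
$\{\chi_1=1\}=E_0\cup(E\cap\Supp\chi)$. Choose a nonnegative
$\chi_2\in\mc C_c^\infty(\Int X)$ equal to $1$ on $\Supp\chi_1$. By Lemma \ref{open} we
subtract $\delta\chi_2g$ from $g_u$, for a small $\delta>0$. Since $\chi_1h+\delta g$ is
positive definite, a partition of unity gives a finite decomposition
\[
\chi_1h+\delta\chi_2g=\chi_2(\chi_1h+\delta g)=\sum_kb_k\zeta_k^2,
\]
with constant covectors $\zeta_k$ and nonnegative $b_k\in\mc C_c^\infty(\Int X)$. We add
these tensors one after another by Proposition \ref{reset}. We obtain a prepared
triple $(u',X',\zeta)$ with
\[
g-g_{u'}=(1-\chi_1)h.
\]
This tensor vanishes on $E\cup E_0$ and is positive definite elsewhere. In particular
$B_{u'}$ solves \eqref{gauss} on $E\cup E_0$, which is the closure of its interior.
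Apply $\Pi_\zeta(\cdot,R_g)$ to the path over $(E\cup E_0)\cap X'$. This changes neither
its ends nor its values over $E\cap\partial X'$. Hence $B_{u'}\sim\widehat B$ over
$E\cup E_0$, and $(H_{E\cup E_0})$ holds.
\epf

\section{Proof of Theorem \ref{th2}}

We call $B$ \emph{flat} if $\gamma(B)=0$. As in the local theory (see \cite{Long}),
flat forms allow us to forget the metric.

\begin{lem}\label{flat}
If $M$ carries a continuous field of flat ordinary forms, then Condition \ref{cond}
holds for every $g$.
\end{lem}

\pf{Lemma \ref{flat}}
By Lemma \ref{retract} and compactness, for small $\varepsilon>0$ there is a nearby
continuous field $B$ with $\gamma(B)=\varepsilon^2R_g$. Take
$\widehat B:=B/\varepsilon$.
\epf

We view $S^2T$ as the space of quadratic polynomials on $T^*$. Let $\mc F$ be the set
of flat forms $B$ such that
\begin{itemize}
\item[(F1)] the multiplication $S^2(\ker B)\to S^4T$ is injective;
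\item[(F2)] every nonzero element of $\ker B$ has rank larger than $n/2$.
\end{itemize}
By \eqref{S}, (F1) means that $\gamma$ is a submersion at $B$. Both conditions are
open, so $\mc F$ is a manifold.

\begin{lem}\label{F1}
The non-ordinary forms have codimension larger than $n$ in $\mc F$.
\end{lem}

\pf{Lemma \ref{F1}}
This set is a finite union of semialgebraic manifolds, on each of which the maximum
over $\eta$ of the rank of $B|_{S^2\ker\eta}$ is constant and less than $m$. Let $B$
belong to one of them. For $\eta$ near a covector where the maximum is reached,
choose smoothly a nonzero $\sigma(\eta)\in\ker B\cap S^2\ker\eta$ and two orthonormal
vectors $w_1(\eta),w_2(\eta)\in Z(B,\eta,0)$.

Since the rank cannot increase along the manifold, the linear forms
$\dot B\mapsto w_\alpha(\eta)\cdot\dot B\sigma(\eta)$ vanish on its tangent space. By
\eqref{inv}, the vectors $\eta'^2w_\beta(\eta')$ are tangent to $\mc F$. The same
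statements hold for their derivatives in $\eta$ and in $\eta'$. The pairing between
the two families is
\[
\sigma(\eta)(\eta'-\eta,\eta'-\eta)\;w_\alpha(\eta)\cdot w_\beta(\eta').
\]
Its mixed second derivative at $\eta'=\eta$ is $-2\sigma(\eta)\delta_{\alpha\beta}$. The
codimension is thus at least twice the rank of $\sigma(\eta)$, which exceeds $n$ by
(F2).
\epf

\begin{lem}\label{F2}
Let $n\geqslant13$. There exist $p-n$ covectors such that the multiplication
$S^2\mc Q\to S^4T$ is injective, where $\mc Q$ is the space of quadratic polynomials
vanishing at these covectors.
\end{lem}

\pf{Lemma \ref{F2}}
Index the coordinates $y_i$ of $T^*$ by $\mathbb Z/n\mathbb Z$, and consider the
monomials $y_iy_j$ with $i+j\in\{1,2,5,7\}$. The twelve nonzero differences of this set
are $\pm1,\dots,\pm6$, and they are distinct modulo $n$. Suppose that $y_iy_j$,
$y_ky_l$, $y_iy_k$ and $y_jy_l$ are all among our monomials. The identity
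$(i+j)-(i+k)=(j+l)-(k+l)$ then forces $j=k$ or $i=l$. Hence distinct unordered pairs
of these monomials have distinct products.

If $n$ is even, $2n-1$ of the monomials are not squares, and we keep them. If $n$ is
odd, $2n-2$ of them are not squares, and we keep them together with one square. Their
span $\mc Q_0$ has the required injectivity property. Its annihilator has dimension
$s_n-2n+1=p-n$. It is spanned by all the $dx_j^2$ except at most one, and by some
products $dx_i\,dx_j$. For each such product we may assume that $dx_j^2$ lies in the
annihilator. Take the covectors $dx_j$ for the squares and $dx_j+\varepsilon\,dx_i$ for
the products. The corresponding space $\mc Q$ tends to $\mc Q_0$ as
$\varepsilon\to0$, and injectivity is an open condition.
\epf

\pf{Theorem \ref{th2}}
By Lemmas \ref{flat} and \ref{F1} and transversality, it suffices to construct a
field with values in $\mc F$. Take $1$-forms $\xi_1,\dots,\xi_p$ and sections
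$v_1,\dots,v_p$ of $N$. Let $\tilde v_j$ be the component of $v_j$ orthogonal to
$v_1,\dots,v_{j-1}$, multiplied by the Gram determinant of these $j-1$ vectors. The
$\tilde v_j$ are polynomial in the $v_j$ and pairwise orthogonal. Hence
\[
B:=\sum_{j=1}^p\xi_j^2\,\tilde v_j
\]
is a smooth field of flat forms. We claim that the values of $(\xi_j,v_j)$ for which
$B\notin\mc F$ form a semialgebraic set of codimension larger than $n$. Generic
sections then avoid this set.

Let $k=p-c$ be the largest integer such that $v_1,\dots,v_k$ are independent. A given
value of $c$ occurs in codimension $c$, so we may assume that $c\leqslant n$. We have
$\tilde v_j\neq0$ exactly for $j\leqslant k$. Thus $\ker B$ consists of the quadratic
polynomials vanishing at $\xi_1,\dots,\xi_k$.

Condition (F1) says that $S\mapsto(S^{abcd}(\xi_j)_a(\xi_j)_b)_{j\leqslant k}$ is
injective on $\mc S$. By Lemma \ref{F2}, there is a nonzero polynomial $P$ in $p-n$
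covectors such that (F1) holds as soon as $P$ is nonzero on some $p-n$ of the
$\xi_1,\dots,\xi_k$. A submanifold of $(T^*)^k$ of codimension at most $n-c$ is locally
a graph over all but at most $n-c$ of the coordinates. Its projection on some
$k-(n-c)=p-n$ of the factors therefore contains an open set, on which $P$ does not
vanish identically. So (F1) fails in codimension larger than $n-c$ in the $\xi_j$, and
in total codimension larger than $n$.

The quadratic polynomials of rank at most $n/2$ form a cone of dimension
$s_n-s_{\lceil n/2\rceil}$. Each nonzero one vanishes at $\xi_1,\dots,\xi_k$ in
codimension at least $k$. So (F2) fails in total codimension at least
\[
c+k-(s_n-s_{\lceil n/2\rceil}-1)=s_{\lceil n/2\rceil}-n+2.
\]
This is larger than $n$ when $s_{\lceil n/2\rceil}\geqslant2n-1$. That inequality holds
for $n=13$, and for $n\geqslant14$ because $n(n+2)/8\geqslant2n-1$. The claim is
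proved. The last assertion of the theorem follows by applying Theorem \ref{th1} to a
constant map.
\epf

\section{Proof of Theorem \ref{th3}}

In both cases $M$ has a nowhere vanishing vector field, so that $TM=H\oplus\R$. Endow
$S^2H$ with the Euclidean structure \eqref{Q0}. The map
\[
B:S^2TM\longrightarrow S^2H\subset S^2H\oplus\R
\]
induced by the projection on $H$ is flat and ordinary. By Lemma \ref{flat}, it
suffices to show that $S^2H\oplus\R$ is isomorphic to $N$.

Let $n=3$. Vector bundles of rank four over a $3$-dimensional complex are classified
by $w_1$ and $w_2$. Wu's formula gives $w_2(M)=w_1(M)^2$, hence $w_1(N)=w_1(M)$ and
$w_2(N)=0$. For a sum of two line bundles we have
$S^2(L_1\oplus L_2)=\R^2\oplus(L_1\otimes L_2)$. By the splitting principle,
$w_1(S^2H)=w_1(H)=w_1(M)$ and $w_2(S^2H)=0$. This proves the first item.

In the second case, $H\oplus\R^k$ is trivial for some $k$. Since
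\[
S^2(H\oplus\R^k)=S^2H\oplus H^{\oplus k}\oplus S^2\R^k,
\]
the bundle $S^2H$ is stably trivial. Thus $S^2H\oplus\R$ and $N$ are stably trivial of
rank $p>n$, and both are trivial.
\epf

\end{document}
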